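\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\df}{\operatorname{def}}

\begin{document}

\title{The non-embeddability of $M_2(M)$ in an ultrapower of $M$}
\author{Claude}
\date{Autonomous unpublished manuscript}
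\maketitle

\begin{abstract}
We construct a II$_1$ factor $M$ with property (T) such that the amplification $M^s$ embeds into an ultrapower of $M^t$ if and only if $t/s$ is an integer. In particular, $M_2(M)$ embeds into no ultrapower of $M$, which settles a question recorded by Farah, Jekel, and Pi. The class of algebras that embed into an ultrapower of $M$ is also not closed under direct sums or tensor products, and the failure for tensor products persists for McDuff factors and for factors of type III$_1$. The factor $M$ can be found inside a model of any effectively enumerable fragment of the theory of the hyperfinite II$_1$ factor. The proofs do not use $\operatorname{MIP}^*=\operatorname{RE}$.
\end{abstract}

\section{Introduction}

Given a II$_1$ factor $M$, call a tracial von Neumann algebra \textbf{$M$-embeddable} if it admits a unital, trace-preserving embedding into an ultrapower of $M$. These algebras are exactly the models of the universal theory of $M$. When $M$ is the hyperfinite II$_1$ factor $\R$, they are the tracial algebras with Kirchberg's \textbf{QWEP}. By $\operatorname{MIP}^*=\operatorname{RE}$ \cite{mip}, not every tracial algebra has QWEP. Goldbring and Hart \cite{GH} deduced that this class has no effective axiomatization and that there are infinitely many universal theories of II$_1$ factors. Arulseelan, Goldbring, and Hart \cite{AGH} carried the undecidability over to C*-algebras and to W*-probability spaces.

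There are thus many notions of embeddability, and one would like to know how far they behave like the classical one. The $\R$-embeddable algebras are closed under direct sums, amplifications, and tensor products, and these operations are used throughout the subject. For a general $M$, even the simplest instance is in doubt: is $M_2(M)$ $M$-embeddable? Farah, Jekel, and Pi \cite{FJP} record this as open, and they assume it in their proof that the theory of a II$_1$ factor is not model complete. The answer is positive if $M$ has QWEP, is existentially closed, or has nontrivial fundamental group. Popa and Vaes \cite{PV} constructed factors for which $M_2(M)$ does not embed into $M$ itself, but an ultrapower offers far more room. Our main result, contained in Theorem \ref{main} below, is that the answer is negative in the strongest possible way:

\begin{thm*}
There is a separable II$_1$ factor $M$ with property (T) such that, for all $s,t>0$, the factor $M^s$ is $M^t$-embeddable if and only if $t/s$ is an integer.
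\end{thm*}

In this respect $M$ behaves like a matrix algebra, since $M_p(\C)$ embeds into an ultrapower of $M_q(\C)$ only if $p$ divides $q$. The amplifications of $M$ have pairwise distinct universal theories, so the first-order fundamental group of \cite{FHS} is trivial for $M$, already at the level of universal sentences. Recent work of Peterson \cite{Pe} distinguishes many full factors by their complete theories, but we know of no earlier pair of stably isomorphic II$_1$ factors with different universal theories.

Direct sums fare no better, as Corollary \ref{sums} shows:

\begin{thm*}
Every embedding of $M$ into an ultrapower of $M$ has trivial relative commutant. The set of joint distributions realized in an ultrapower of $M$ is not convex, and no II$_1$ factor with the same universal theory as $M$ has property Gamma.
\end{thm*}

Tensoring with $\R$ restores closure under direct sums and amplifications. It does not restore closure under tensor products, and neither does tensoring with the hyperfinite III$_1$ factor $\R_\infty$. The following combines Theorems \ref{main} and \ref{typeIII}:

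\begin{thm*}
For every $k\geq1$, the factor $M^{\otimes(k+1)}$ is not $(M^{\otimes k}\ot\R)$-embeddable. It also does not embed, as a W*-probability space, into an ultrapower of $M^{\otimes k}\ot\R_\infty$.
\end{thm*}

Finally, no effective set of axioms true in $\R$ rules out this behavior. This is Theorem \ref{effective}:

\begin{thm*}
If $T$ is an effectively enumerable set of sentences true in $\R$, then $M$ can be chosen to embed into a model of $T$.
\end{thm*}

Since $M$ cannot have QWEP, this strengthens the main theorem of \cite{GH}, on which the results of \cite{AGH} rest.

The idea of the proof is as follows. We take a finitely presented ring that has no nonzero finite module, although this cannot be proved. In a suitable model of set theory it then has a smallest one, of nonstandard size. From this module we build a representation of a Kazhdan group $G$ by matrices of nonstandard size $d$, and $M$ is the factor that it generates. Conversely, any representation of $G$ of the same kind, even one that holds only up to infinitesimal errors, gives back finite modules. They force its dimension to be a multiple of $d$, up to an infinitesimal relative error. The factor $M$ depends on the model, and we do not have an explicit example.

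Several ingredients have close antecedents. The group $G$ is a variation on the block triangular groups of de Cornulier \cite{dC}, whose approximation properties were studied by Thom \cite{Th} and by Burton and Juschenko \cite{BJ}. The extraction of exact finite groups from approximations of Kazhdan groups is due, for permutations, to Kun and Thom \cite{KT} and to Alekseev and Thom \cite{AT}. Alekseev, Liu, and Thom \cite{ALT} proved that commutants of Kazhdan groups in matrix ultraproducts are internal, and obtained a non-hyperlinear group. Their theorem does not transfer to our model, so Section \ref{pieces} proves the consequence that we need. We claim no novelty for the method of that section, which should be credited to \cite{Kun} and \cite{ALT}. For other recent proofs and strengthenings of $\operatorname{MIP}^*=\operatorname{RE}$, see \cite{new1,new2}.

We refer to \cite{GH} for the notions of effective continuous logic, which are needed only at the end of Section \ref{failure}.

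\section{Reminders on nonstandard matrix algebras}

We write $\|\cdot\|_{\HS}$ and $\|\cdot\|_2$ for the unnormalized and normalized Hilbert--Schmidt norms. We will use the following theorem of Gowers and Hatami \cite{GoHa}.

\begin{fact}\label{gh}
There is an integer $C$ with the following property. Let $B$ be a finite group, let $0<\epsilon<1/16$, and let $f:B\to U(m)$ satisfy $\|f(bb')-f(b)f(b')\|_2<\epsilon$ for all $b,b'$. Then there are $m\leq m'\leq(1+C\epsilon)m$ and a representation $\rho:B\to U(m')$ with $\|(f(b)\oplus1)-\rho(b)\|_2\leq C\epsilon$ for all $b$.
\end{fact}

Fix an effectively enumerable set $\mathsf S$ of sentences of set theory that are true in $V_{\omega+\omega}$. We require that it contain Zermelo set theory with choice and Fact \ref{gh}, for a fixed value of $C$.

\begin{lem}\label{ring}
There is a finitely presented unital $\F_2$-algebra $A$ that has no nonzero finite module, while the statement that it has one is consistent with $\mathsf S$.
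\end{lem}

\begin{proof}
By a theorem of Slobodskoi \cite{Sl} (see also \cite{BW}), there is a finitely presented group $K$ for which no algorithm decides whether a word $w$ survives in some finite quotient. Let $A_w$ be obtained from $\F_2[K]$ by adjoining four noncommuting variables and the relation
\[
y_1(w-1)y_2+y_3(w-1)y_4=1.
\]
A nonzero finite $A_w$-module gives a finite quotient in which $w$ survives. Conversely, if $w$ survives in a finite quotient $Q$, then $w-1$ has rank at least $|Q|/2$ on $\F_2[Q]$, so the relation can be solved by operators on that space.

The set of $w$ for which $A_w$ has a nonzero finite module is therefore enumerable and undecidable. The set of $w$ for which $\mathsf S$ proves that there is no such module is enumerable and disjoint from the first set. Hence some $w$ lies in neither.
\end{proof}

Fix such an $A$, and an $\aleph_1$-saturated model of $\mathsf S$ in which $A$ has a nonzero finite module. We use the vocabulary of nonstandard analysis. Objects of the model are \textbf{internal}, $\st$ denotes the standard part (with $\infty$ allowed as a value), and $x=o(y)$ means that $x/y$ is infinitesimal. The model is \emph{not} elementarily equivalent to $V_{\omega+\omega}$, so there is no transfer principle. Internally we use only Fact \ref{gh} and elementary counting and linear algebra. Property (T) is applied only outside the model.

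Let $\nu$ be the least dimension of a nonzero, internally finite left $A$-module. It is nonstandard. By duality, it is also the least dimension for right modules.

For an internal positive integer $m$, let $\cM_m$ be the algebra of internal $m\times m$ complex matrices of finite operator norm, modulo those with infinitesimal $\|\cdot\|_2$. The following facts are proved exactly as for tracial ultraproducts, using saturation.

\begin{fact}\label{hull}
\
\begin{enumerate}
\item $\cM_m$ is a finite factor, of type II$_1$ if $m$ is nonstandard. Its contractions, projections, and unitaries lift to internal matrices of the same kind.
\item If $m$ is nonstandard and $\st(m'/m)=t\in(0,\infty)$, then $\cM_{m'}\cong\cM_m^t$. Moreover, $\cM_m\ot\cM_{m'}$ embeds into $\cM_{mm'}$.
\item A countable system of $*$-polynomial equations that has approximate unitary solutions in $\cM_m$ has an exact one. Every separable $\cM_m$-embeddable algebra embeds into $\cM_m$.
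\end{enumerate}
\end{fact}

Call a function on a power of the unit ball of $\cM_m$, with values in $\cM_m$ or $\mathbb R$, \textbf{liftable} if it is induced by an internal function on internal contractions. Liftability is preserved by composition and by taking the supremum over a variable. By saturation, it is also preserved by bounded uniform limits in $\|\cdot\|_2$.

\begin{lem}\label{finite}
Let $\phi\geq0$ be a liftable function on the unit ball of $\cM_m$, with zeroset $X$. Suppose that distinct points of $X$ are at $\|\cdot\|_2$-distance at least $1$, and that there is $\delta>0$ such that $\phi(x)\leq\delta$ implies $\operatorname{dist}(x,X)<1/10$. Then some internally finite set of contractions maps bijectively onto $X$.
\end{lem}

\begin{proof}
Take $\delta$ rational, let $\tilde\phi$ be an internal lift of $\phi$, and let $Y=\{x:\tilde\phi(x)\leq\delta\}$. The relation $\|x-y\|_2\leq1/2$ is an internal equivalence relation on $Y$, and its classes correspond bijectively to the points of $X$. By internal compactness of the unit ball, the set of classes is internally finite. Choose internally from each class an element at which $\tilde\phi$ is within a fixed infinitesimal of its infimum on that class. Each class contains a lift of a point of $X$, so $\tilde\phi$ is infinitesimal at the chosen element. That element therefore lifts the corresponding point of $X$.
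\end{proof}

\section{A Kazhdan group and its basic representation}

Write $x_{ij}(r)=1+rE_{ij}$ for the elementary matrices over $A$. The following is due to Ershov and Jaikin-Zapirain \cite{EJ}, together with Kassabov's relative property (T) \cite{Ka}.

\begin{fact}\label{ej}
For every finitely generated unital ring $B$ and every $l\geq3$, the groups $\EL_l(B)$ and $B^l\rtimes\EL_l(B)$ have property (T), for both row and column vectors.
\end{fact}

Recall also that a group which is a finite product of Kazhdan subgroups is Kazhdan, since its affine isometric actions on Hilbert spaces have bounded orbits.

Given $n\geq9$, let $H$ be the group generated by the $x_{ij}(r)$ with $0\leq i\leq n$, $1\leq j\leq n$, and $i\neq j$. It acts on the column space $A^{n+1}$, with basis $e_0,\dots,e_n$, and fixes $e_0$. Let $P\leq H$ be generated by those $x_{ij}(r)$ with $j\neq1$; it fixes $e_1$. Thus
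\[
H=A^n\rtimes\EL_n(A),\qquad P=(A^{n-1})^2\rtimes\EL_{n-1}(A),
\]
and both groups are Kazhdan.

\begin{lem}\label{constant}
There is $C_0\geq1$, depending only on $A$, such that the following holds whenever $n\equiv9\pmod{12}$. In a unitary representation of $H$ or of $P$, a vector that is moved by at most $\epsilon$ by each of the above generators is within $C_0n\epsilon$ of an invariant vector.
\end{lem}

\begin{proof}
Let $l=n$ or $l=n-1$, and write $l=jk$ with $j\in\{3,4\}$. Then $\EL_l(A)=\EL_j(M_k(A))$. The ring $M_k(A)$ is generated by the cyclic permutation matrix and the matrices $rE_{11}$, where $r$ is $1$ or one of the finitely many generators of $A$. So $\EL_l(A)$ is a quotient of $\EL_j(B)$, for a finitely generated free algebra $B$ that does not depend on $n$. Each standard generator of $\EL_j(B)$ is sent to a product of at most $k$ elementary matrices.

By Fact \ref{ej}, all of $\EL_l(A)$ moves the vector by $O(n\epsilon)$. So does the abelian normal subgroup, whose elements are products of at most $2n$ generators. Now take the point of least norm in the closed convex hull of the orbit.
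\end{proof}

Choose $C_0$ to work for both $A$ and $A^{\mathrm{op}}$. For the rest of the paper, fix $n\equiv9\pmod{12}$ so large that
\begin{equation}\label{theta}
\theta:=160\,C_0^2n^22^{-n}\quad\text{satisfies}\quad 10^5C_0^2n^2\theta\leq1.
\end{equation}

Let $I_1,\dots,I_4$ be disjoint sets of size $n$, with subscripts read modulo $4$. Put $I=\{0\}\sqcup I_1\sqcup I_3$ and $J=I_2\sqcup I_4\sqcup\{\infty\}$, and let $D$ be the additive group of $I\times J$ matrices over $A$. We attach three groups to each \textbf{block} $a\in\{1,2,3,4\}$.
\begin{itemize}
\item For odd $a$, let $H_a\leq\operatorname{GL}_I(A)$ be generated by the $x_{ij}(r)$ with $i\in\{0\}\cup I_a$ and $j\in I_a$. Let $D_a\leq D$ consist of the matrices supported on the rows $\{0\}\cup I_a$, and let $N_a\leq D_a$ consist of those that are also supported on the column $\infty$.
\item For even $a$, let $H_a\leq\operatorname{GL}_J(A)$ be generated by the $x_{ij}(r)$ with $i\in I_a$ and $j\in I_a\cup\{\infty\}$. Let $D_a\leq D$ consist of the matrices supported on the columns $I_a\cup\{\infty\}$, and let $N_a\leq D_a$ consist of those that are also supported on the row $0$.
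\end{itemize}
The group $H_1$ commutes with $H_3$, and $H_2$ commutes with $H_4$. Define
\[
G:=D\rtimes(H_1\times H_2\times H_3\times H_4),
\]
where the odd factors act by $B\mapsto gB$ and the even ones by $B\mapsto Bh^{-1}$. The matrix unit $z:=E_{0\infty}\in D$ is a central involution of $G$. Set $\Gamma_a:=D_a\rtimes H_a$, and let $K_a$ be the product of the $\Gamma_b$ with $b\neq a$.

\begin{lem}\label{group}
\
\begin{enumerate}
\item The groups $\Gamma_a$ and $K_a$ are normal Kazhdan subgroups, and $G=K_a\rtimes H_a$. In particular, $G$ is Kazhdan.
\item $N_a$ is contained in $\Gamma_{a+1}$ and commutes with $K_a$.
\item For odd $a$, the triple $(H_a,N_a,z)$ is isomorphic to $(H,A^{n+1},e_0)$. For even $a$, the same holds with $A^{\mathrm{op}}$ in place of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Transposition exchanges odd blocks with even blocks and $A$ with $A^{\mathrm{op}}$, so assume that $a$ is odd. We have $(g-1)D\subseteq D_a$ for $g\in H_a$. The other odd factor fixes $D_a$ pointwise, and the even factors preserve it. Hence $\Gamma_a$ is normal.

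For $j\in J$, let $D^j$ consist of the matrices supported on $I_a\times\{j\}$. The groups $H_a$ and $D^j\rtimes\EL_{I_a}(A)$ are Kazhdan. The element $rE_{0j}\in D$ is the commutator of some $x_{0i}(1)\in H_a$ with an element of $D^j$. So $\Gamma_a$ is a finite product of Kazhdan subgroups. Since $D_2+D_4=D$, we have $K_a=D\rtimes\prod_{b\neq a}H_b$, which gives (1). Items (2) and (3) are read off from the supports.
\end{proof}

\begin{defn}
A homomorphism from $G^k$ to the unitary group of a tracial von Neumann algebra is a \textbf{signed representation} if it sends each of the $k$ copies of $z$ to $-1$. It is \textbf{irreducible} if its image has trivial relative commutant in that algebra.
\end{defn}

Set $d:=2^{4n\nu}$. Let $V$ be an internal $A$-module of dimension $\nu$, and fix $v_\infty\in V$ and $\lambda_0\in V^*$ with $\lambda_0(v_\infty)=1$. There are $d$ pairs $(\lambda,v)$ in which $\lambda\in(V^*)^I$ is a row with $0$-entry $\lambda_0$ and $v\in V^J$ is a column with $\infty$-entry $v_\infty$. An element $g$ of an odd factor and an element $h$ of an even factor permute these pairs by $(\lambda,v)\mapsto(\lambda g^{-1},hv)$. Let $B\in D$ act on functions of $(\lambda,v)$ as multiplication by $(-1)^{\lambda Bv}$. This defines a signed representation
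\[
\sigma:G\to U(\cM_d).
\]
The next three sections prove the following theorem, from which all of our results are derived.

\begin{thm}\label{dimension}
Let $k\geq1$ be a standard integer. If $G^k$ has a signed representation in $\cM_m$, then $\st(m/d^k)\in\{1,2,3,\dots\}\cup\{\infty\}$.
\end{thm}

\section{The module of an ergodic action}\label{ergodic}

In this section, $H$ acts ergodically and in a trace-preserving way on an abelian tracial von Neumann algebra $Z$. Nothing here is nonstandard, and everything applies equally to $A^{\mathrm{op}}$.

Let $\Sym(Z)$ be the group of self-adjoint unitaries of $Z$. We write it additively and regard its elements as $\F_2$-valued functions on a probability space $(X,\mu)$. In arguments involving points of $X$, we tacitly pass to a separable invariant subalgebra. Put $|u|:=\mu(u\neq0)$.

Let $L=\operatorname{SL}_n(\F_2)\leq H$, acting on $\F_2^n=\operatorname{span}_{\F_2}(e_1,\dots,e_n)$. The stabilizer of $e_1$ in $L$ lies in $P$. So, for a $P$-invariant $u\in\Sym(Z)$, we may define $u_{ge_1}:=gu$ for $g\in L$, and $u_0:=0$. We have
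\begin{equation}\label{hyper}
x_{ij}(r)u_v=u_v\quad\text{whenever }v_j=0.
\end{equation}
Indeed, if $v\neq0$, choose $g\in L$ with $ge_1=v$ and $e_j^Tg=e_2^T$. Then $g^{-1}x_{ij}(r)g$ is a product of elements $x_{i'2}(r')$, and these lie in $P$.

The \textbf{defect} of $u$ is $\df(u):=|u_v+u_w+u_{v+w}|$, which is the same for all independent pairs $(v,w)$. Let $W(Z)$ be the group of $P$-invariant elements of defect $0$.

\begin{lem}\label{module}
The map $\beta\mapsto\beta(e_1)$ is a bijection from the set of $H$-equivariant additive maps $\beta:A^{n+1}\to\Sym(Z)$ onto $W(Z)$.
\end{lem}

\begin{proof}
Clearly $\beta(e_1)\in W(Z)$. It determines $\beta$, since the orbit of $e_1$ generates $A^{n+1}$ additively. Conversely, let $u\in W(Z)$. For $0\leq i\leq n$ and $r\in A$, choose $j\geq1$ with $j\neq i$ and set
\[
u_i(r):=x_{ij}(r)u_{e_j}-u_{e_j}.
\]
This does not depend on $j$. To see this, apply the identity $x_{ij}(r)x_{jk}(1)=x_{ik}(r)x_{jk}(1)x_{ij}(r)$ to $u_{e_k}$. Using \eqref{hyper} and $x_{jk}(1)u_{e_k}=u_{e_j}+u_{e_k}$, we get
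\[
x_{ij}(r)u_{e_j}+u_{e_k}=u_{e_j}+x_{ik}(r)u_{e_k}.
\]

If $l\neq i$, then $x_{kl}(r')$ fixes $u_i(r)$: choosing $j\notin\{i,k,l\}$, it commutes with $x_{ij}(r)$ and fixes $u_{e_j}$. It follows that $u_i(r+r')=u_i(r)+u_i(r')$. Finally, for $i\geq1$ and $j\notin\{i,k\}$, applying $x_{ki}(r')x_{ij}(r)=x_{kj}(r'r)x_{ij}(r)x_{ki}(r')$ to $u_{e_j}$ gives
\[
x_{ki}(r')u_i(r)=u_i(r)+u_k(r'r).
\]
Thus $\beta(\sum_ie_ir_i):=\sum_iu_i(r_i)$ is additive and equivariant, and $\beta(e_1)=u$.
\end{proof}

We identify $\beta$ with $\beta(e_1)$. Then $W(Z)$ is a left $A$-module under $(r\beta)(w):=\beta(wr)$. By ergodicity, $\lambda(\beta):=\beta(e_0)$ is constant, and so defines a linear functional $\lambda:W(Z)\to\F_2$.

Our aim is to show that $W(Z)$ is discrete and that it contains a point near every element of small defect. Both facts come from the next estimate.

\begin{lem}\label{variance}
Let $u$ be $P$-invariant, and let $\Phi:\F_2^3\to\{0,1\}$. Let $f$ be the average of the functions $f_{v,w}:=\Phi(u_v,u_w,u_{v+w})$ over all independent pairs $(v,w)$, and put $\delta=\int f\,d\mu$. Then $\|f-\delta\|_2^2\leq\theta\delta$.
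\end{lem}

\begin{proof}
For a nonzero functional $\xi$ on $\F_2^n$, let $f_\xi$ be the corresponding average over the pairs in $\ker\xi$. A random $\xi$ vanishes on a given $j$-dimensional subspace with probability $q_j=(2^{n-j}-1)/(2^n-1)$. Hence, at each point of $X$, the mean of $f_\xi$ over $\xi$ is $f$.

Consider the events that $\xi$ vanishes on each of two given planes. If the planes meet trivially, their covariance is $q_4-q_2^2\leq0$, and otherwise it is at most $q_2$. A random plane meets a given plane nontrivially with probability at most $9/(2^n-1)$. So the variance of $f_\xi$ at a point is at most
\[
\frac{9f}{(2^n-1)q_2}\leq40\cdot2^{-n}f.
\]
Since $L$ fixes $f$ and permutes the $f_\xi$ transitively, integration gives $\|f-f_\xi\|_2^2\leq40\cdot2^{-n}\delta$ for every $\xi$.

When $\xi$ is the $j$th coordinate, $f_\xi$ is fixed by every $x_{ij}(r)$, by \eqref{hyper}. Thus each generator of $H$ moves $f$ by at most $2(40\cdot2^{-n}\delta)^{1/2}$. Lemma \ref{constant} and ergodicity finish the proof.
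\end{proof}

\begin{prop}\label{stable}
\
\begin{enumerate}
\item If $u\in W(Z)$ is nonzero, then $|u|\geq1/4$.
\item If $u$ is $P$-invariant and $\df(u)\leq1/20$, then there is $\tilde u\in W(Z)$ with $|u+\tilde u|\leq6\df(u)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply Lemma \ref{variance} to the indicator of $u_v\neq0$, so that $\delta=|u|$. At almost every point, $v\mapsto u_v$ is linear, so $f=0$ or $f\geq1/2$. Hence $\delta/2\leq\int f^2\leq\delta^2+\theta\delta$, and $\delta\geq1/2-\theta$.

(2) Apply Lemma \ref{variance} to the indicator of $u_v+u_w\neq u_{v+w}$, so that $\delta=\df(u)$. By Chebyshev's inequality, the $L$-invariant set $B=\{f>1/10\}$ has measure at most $400\theta\delta$.

We use the linearity test of Blum, Luby, and Rubinfeld \cite{BLR}, in the sharp form of \cite{BCHKS}: a function $\F_2^n\to\F_2$ that fails to be additive on a fraction $\rho$ of all pairs differs from some linear function on a fraction at most $\rho$ of its domain. The map $v\mapsto u_v(x)$ is always additive on dependent pairs. So, for $x\notin B$, it is within $f(x)\leq1/10$ of a linear function $\ell_x$. This function is unique, as distinct linear functions differ on half of the domain. Put $\ell_x=0$ for $x\in B$, and set $u'_v(x):=\ell_x(v)$ and $u':=u'_{e_1}$.

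The family $(u'_v)$ is linear in $v$ and $L$-equivariant. Averaging over $v\neq0$ gives
\[
|u+u'|\leq2\delta+\mu(B).
\]
Let $g=x_{ij}(r)$ with $j\neq1$, and suppose that $x$ and $g^{-1}x$ lie outside $B$. By \eqref{hyper}, the functions $\ell_x$ and $\ell_{g^{-1}x}$ differ on at most $2/5$ of the hyperplane $\{v_j=0\}$. They therefore agree on this hyperplane, which contains $e_1$. Hence $|gu'+u'|\leq2\mu(B)$.

View $u'$ as a $\{0,1\}$-valued function, take its conditional expectation onto the $P$-invariant functions, and round at $1/2$. By Lemma \ref{constant}, this gives a $P$-invariant $u''$ with $|u'+u''|\leq8C_0^2n^2\mu(B)$. By \eqref{theta},
\[
\df(u'')\leq3|u'+u''|\leq\delta/2\qquad\text{and}\qquad|u+u''|\leq3\delta.
\]
Iterating produces a Cauchy sequence, whose limit is the required $\tilde u$.
\end{proof}

\section{The dimension of an irreducible representation}

For the group $G^k$ we have $4k$ blocks. We regard $H_a$, $N_a$, and $\Gamma_a$ as subgroups of the relevant factor, and we compute $a+1$ within that factor. Now $K_a$ denotes the product of all the $\Gamma_b$ with $b\neq a$. Lemma \ref{group} remains true with $G^k$ in place of $G$.

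\begin{prop}\label{irred}
Theorem \ref{dimension} holds for irreducible signed representations.
\end{prop}

\begin{proof}
Let $\pi:G^k\to U(\cM_m)$ be such a representation, and write $Y^c:=Y'\cap\cM_m$. For each block $a$, define
\[
Z_a:=\pi(\Gamma_{a+1})^{cc}\cap\pi(K_a)^c.
\]
If $b+1\neq a$, then $\Gamma_{b+1}\leq K_a$, so $Z_a$ commutes with $Z_b$. For any two blocks, equal or not, we have $b+1\neq a$ or $a+1\neq b$. Hence the $Z_a$ are abelian and commute with one another. (This is the reason for using four blocks rather than two.)

By normality, $H_a$ acts on $Z_a$ by conjugation. The action is ergodic, because $G^k=K_aH_a$ and $\pi$ is irreducible. Let $W_a:=W(Z_a)$, with its functional $\lambda_a$. It is a left or a right $A$-module, according to the parity of $a$. We write the formulas for left modules. By Lemma \ref{group}, the restriction $\pi|_{N_a}$ is an element of $W_a$. Since $\pi$ is signed, $\lambda_a\neq0$.

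\medskip\noindent\textbf{Claim 1:} $W_a$ can be identified with an internally finite $A$-module on which $\lambda_a$ is internal.

\noindent\textbf{Proof of Claim 1:} For a Kazhdan subgroup $K\leq G^k$, let $E_K$ be the conditional expectation onto $\pi(K)^c$. By spectral gap, $E_K$ is a limit of convex combinations of the maps $\operatorname{Ad}\pi(g)$, $g\in K$, uniformly on the unit ball. So $E_K$ is liftable.

Let $P_a$ be the copy of $P$ in $H_a$. The group $K_aP_a$ is Kazhdan. Let $g_1,g_2\in\pi(H_a)$ be the images of elements of $L$ that send $e_1$ to $e_2$ and to $e_1+e_2$, respectively. The function
\begin{align*}
\phi(x):={}&\sup_{\|y\|\leq1}\|[x,E_{\Gamma_{a+1}}(y)]\|_2+\|x-E_{K_aP_a}(x)\|_2\\
&+\|x-x^*\|_2+\|x^2-1\|_2+\|x\,(g_1xg_1^*)(g_2xg_2^*)-1\|_2
\end{align*}
is liftable, and its zeroset is $W_a$.

Suppose that $\phi(x)$ is small. Averaging over the unitary group of $\pi(\Gamma_{a+1})^c$ shows that $x$ is near a contraction in $\pi(\Gamma_{a+1})^{cc}$. This algebra is normalized by $\pi(G^k)$, and so is preserved by $E_{K_aP_a}$. Hence $x$ is near a $P_a$-invariant contraction in $Z_a$. The sign of its real part is a $P_a$-invariant element of $\Sym(Z_a)$ that is near $x$ and has small defect. By Proposition \ref{stable}(2), $x$ is near $W_a$. By Proposition \ref{stable}(1), distinct points of $W_a$ are at $\|\cdot\|_2$-distance at least $1$.

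Lemma \ref{finite} now gives an internally finite set of representatives for $W_a$. The group law, the action of each generator of $A$, and the map $\beta\mapsto\beta(e_0)$ are given by fixed words in their arguments and in $\pi(H_a)$. Evaluating such a word on representatives and passing to the nearest representative (or the nearer of $\pm1$) is an internal operation. Thus all of these operations are internal. They satisfy the module identities exactly, because the representatives are in bijection with $W_a$. This proves the claim.

\medskip
Consider the internally finite vector space $B:=\F_2\oplus\bigoplus_aW_a^n$. Returning to multiplicative notation in the $Z_a$, define a homomorphism $\rho:B\to U(\cM_m)$ by
\[
\rho\big(\epsilon,(\beta_{a,i})\big):=(-1)^\epsilon\prod_a\prod_{i=1}^n\beta_{a,i}(e_i).
\]
It has an internal lift. The group $\tilde H:=\prod_aH_a$ acts on $B$ by internal linear maps: the element $x_{ij}(r)\in H_a$ adds $r\beta_{a,j}$ to $\beta_{a,i}$ if $i\geq1$, and it adds $\lambda_a(r\beta_{a,j})$ to $\epsilon$ if $i=0$. By equivariance of the $\beta_{a,i}$,
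\begin{equation}\label{covariant}
\pi(h)\rho(b)\pi(h)^*=\rho(hb)\qquad(h\in\tilde H,\ b\in B).
\end{equation}

Let $\Omega$ be the set of internal linear functionals on $B$ that take the value $1$ at $(1,0)$. We identify $\Omega$ with $\prod_a(W_a^*)^n$. In the dual action of $\tilde H$, the element $x_{ij}(r)\in H_a$ adds $\omega_{a,i}\circ r$ to the coordinate $\omega_{a,j}$, with the convention that $\omega_{a,0}=\lambda_a$. Fix a finite symmetric generating set of $\tilde H$, and let $\mathbf H$ be the internal permutation group of $\Omega$ that it generates.

\medskip\noindent\textbf{Claim 2:} The size of every $\mathbf H$-orbit is divisible by $d^k$.

\noindent\textbf{Proof of Claim 2:} Let $U_a$ be the set of $\eta\in W_a^*$ such that, for every $j$, translation by $\eta$ in the coordinate $(a,j)$ belongs to $\mathbf H$. This is an internal subgroup, and it contains $\lambda_a\neq0$. The commutator of $x_{ij}(r)$ with translation by $\eta$ in the coordinate $(a,i)$ is translation by $\eta\circ r$ in the coordinate $(a,j)$. So $U_a$ is a nonzero submodule of $W_a^*$, and $\dim U_a\geq\nu$. The subgroup $\prod_aU_a^n$ of $\mathbf H$ acts freely on $\Omega$. Its order is a power of $2$ that is at least $2^{4kn\nu}=d^k$. This proves the claim.

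\medskip
The supremum of an internal set of infinitesimals is infinitesimal, so the lift of $\rho$ is multiplicative up to a uniform infinitesimal error. Apply Fact \ref{gh} to its restriction to $\bigoplus_aW_a^n$. After changing $m$ by $o(m)$, which does not change $\cM_m$, we may assume that $\rho$ is an exact internal representation with $\rho(1,0)=-1$. For $\omega\in\Omega$, let $\mu(\omega)$ be the multiplicity of the character $(-1)^\omega$ in $\rho$. Then $\sum_\omega\mu(\omega)=m$.

Let $h$ be a generator of $\tilde H$, let $u$ be a unitary lift of $\pi(h)$, and put
\[
T:=\frac1{|B|}\sum_{b\in B}\rho(hb)^{-1}u\rho(b).
\]
By \eqref{covariant}, $\|T-u\|_{\HS}^2=o(m)$, so $T$ has rank $m-o(m)$. Moreover, $T\rho(b)=\rho(hb)T$, so $T$ maps the $\omega$-eigenspace into the $h\omega$-eigenspace. Thus $\sum_\omega\min(\mu(\omega),\mu(h\omega))=m-o(m)$, and consequently
\[
\sum_\omega\big|\sqrt{\mu(\omega)}-\sqrt{\mu(h\omega)}\big|^2\leq\sum_\omega|\mu(\omega)-\mu(h\omega)|=o(m).
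\]

Let $\Delta$ be the Laplacian of the Kazhdan group $\tilde H$. By Ozawa's theorem \cite{Oz}, there is a rational $\kappa>0$ such that $\Delta^2-\kappa\Delta$ is a finite combination, with positive rational coefficients, of Hermitian squares in $\mathbb Q[\tilde H]$. This single identity holds exactly for the internal permutation matrices by which $\tilde H$ acts on $\ell^2(\Omega)$. So the internal spectrum of $\Delta$ lies in $\{0\}\cup[\kappa,\infty)$.

It follows that $\sqrt\mu$ is within $o(\sqrt m)$, in $\ell^2$, of a function that is constant on $\mathbf H$-orbits. By Cauchy--Schwarz, $\mu$ is within $o(m)$ of such a function in $\ell^1$. We may take the latter to be integer-valued, by using a median of $\mu$ on each orbit. By Claim 2, $m=jd^k+o(m)$ for some internal integer $j\geq0$. Necessarily $j\geq1$, and the proposition follows.
\end{proof}

\section{The existence of irreducible representations}\label{pieces}

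It remains to find an irreducible representation inside an arbitrary one. The difficulty is that the irreducible pieces may have infinitesimal relative dimension, so that the errors could be large on any one of them. Following Kun \cite{Kun}, we produce many pieces and average over them.

Let $S$ be a finite generating set of $G^k$, and let $F$ be the free group on $S$. Let $\cN\leq F$ be the preimage of the subgroup generated by the copies of $z$, and let $\chi:\cN\to\{\pm1\}$ be the character that sends each copy to $-1$. A signed representation is then a unitary representation of $F$ that restricts to $\chi$ on $\cN$.

Given unitary matrices $(u_s)_{s\in S}$, write $\partial y:=\sum_s\|[u_s,y]\|_{\HS}^2$, and write $|p|$ for the rank of a projection $p$. We begin with two lemmas of linear algebra. The first is a form of Connes' trick \cite{Co}.

\begin{lem}\label{cut}
Let $y$ be self-adjoint, let $a>0$, and put $q_t=1_{(t,\infty)}(y)$. Then there is $t\in[a,2a]$ with $\partial q_t\leq a^{-1}(2|S|\,|q_a|\,\partial y)^{1/2}$.
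\end{lem}

\begin{proof}
Diagonalize $y$, with eigenvalues $y_i$. For a unitary $u$, the matrix $(|u_{ij}|^2)$ is doubly stochastic, so Cauchy--Schwarz gives
\[
\int_a^{2a}\|[u,q_t]\|_{\HS}^2\,dt\leq\sum_{\max(y_i,y_j)>a}|u_{ij}|^2|y_i-y_j|\leq(2|q_a|)^{1/2}\|[u,y]\|_{\HS}.
\]
Sum over $S$ and apply Cauchy--Schwarz again.
\end{proof}

\begin{lem}\label{resolvent}
Given $m\times m$ matrices $a_0,\dots,a_N$, set $R_{-1}=1$, $R_i=(1+\sum_{j\leq i}a_ja_j^*)^{-1}$, and $\Delta_i=R_{i-1}-R_i$. Define $R_i'$ and $\Delta_i'$ in the same way from $a_0',\dots,a_N'$. Then both $\sum_i\|\Delta_i-\Delta_i'\|_{\HS}^2$ and $\|R_N-R_N'\|_{\HS}^2$ are at most $16\sum_j\|a_j-a_j'\|_{\HS}^2$.
\end{lem}

\begin{proof}
Work in $\C^m\oplus(\C^m)^{N+1}$, and let $l$ be its dimension. Let $Q_i$ be the projection onto the space of vectors $(\sum_{j\leq i}a_j\xi_j;\xi_0,\dots,\xi_i,0,\dots,0)$, and define $Q_i'$ similarly. The compression of $Q_i$ to the first summand is $1-R_i$. The operator
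\[
Y(\eta;\xi):=\Big(\eta+\sum_j(a_j'-a_j)\xi_j;\ \xi\Big)
\]
maps the range of $Q_i$ onto the range of $Q_i'$. It satisfies $\det Y=1$, $\Tr Y=l$, and $\|Y-1\|_{\HS}^2=\sum_j\|a_j-a_j'\|_{\HS}^2$.

In an orthonormal basis adapted to the flag $(Q_i)$, write $Y=UT$ with $U$ unitary and $T$ upper triangular with positive diagonal. Then $UQ_iU^*=Q_i'$. The diagonal entries of $T$ have product $1$, so $\Tr T\geq l$. Therefore
\[
\|Y-U\|_{\HS}^2=\|Y\|_{\HS}^2+l-2\Tr T\leq\|Y\|_{\HS}^2-l=\|Y-1\|_{\HS}^2,
\]
and $\|U-1\|_{\HS}\leq2\|Y-1\|_{\HS}$. For pairwise orthogonal projections $E_i$, we have $\sum_i\|[U,E_i]\|_{\HS}^2\leq4\|U-1\|_{\HS}^2$. Apply this to the projections $Q_i-Q_{i-1}$, and to $Q_N$ alone, and compress to the first summand.
\end{proof}

\begin{prop}\label{piece}
If $G^k$ has a signed representation in $\cM_m$, then it has an irreducible signed representation in $\cM_{m'}$ for some $m'\leq m$.
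\end{prop}

\begin{proof}
Lift the generators to internal unitaries $u_s$, and write $u_w$ for the resulting representation of $F$. By saturation, there is an internal projection $e$ such that $|1-e|=o(m)$ and the operator norm $\|(u_w-\chi(w))e\|$ is infinitesimal for every $w\in\cN$. Indeed, finitely many of these requirements are met, to any standard precision, by a spectral projection of a finite sum $\sum_w|u_w-\chi(w)|^2$. Fix an infinite $\Lambda$ with $\Lambda|1-e|=o(m)$.

For a standard $\epsilon_0>0$, let $\mathcal P$ be the internal set of nonzero projections $p$ with $\|(1-e)p\|^2\leq1/\Lambda$ and $\partial p\leq\epsilon_0|p|$.

\medskip\noindent\textbf{Claim:} If $\epsilon_0$ is small enough, then for each $p\in\mathcal P$ there is a projection $q$ with $\|p-q\|_{\HS}^2\leq|p|/100$ and $\partial q=o(|p|)$.

\noindent\textbf{Proof of Claim:} Consider the internal matrices for which $\|\cdot\|_{\HS}/|p|^{1/2}$ is finite, modulo those for which it is infinitesimal. By saturation they form a Hilbert space, and $F$ acts on it by conjugation. The class of $p$ is fixed by $\cN$, and the $\cN$-fixed vectors carry a representation of $G^k$.

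By property (T), for $\epsilon_0$ depending only on $G^k$ and $S$, there is a matrix $y$ with $\partial y=o(|p|)$ and $\|y-p\|_{\HS}^2\leq|p|/900$. We may take $y$ to be self-adjoint. For $t\in[1/3,2/3]$, expanding in eigenbases of $y$ and $p$ gives $\|1_{(t,\infty)}(y)-p\|_{\HS}\leq3\|y-p\|_{\HS}$. The ranks of two projections differ by at most the square of their Hilbert--Schmidt distance, so these spectral projections have rank at most $1.01|p|$. Lemma \ref{cut} with $a=1/3$ proves the claim.

\medskip
For $p\in\mathcal P$, choose internally a projection $q(p)$ that minimizes $\partial q$ subject to $\|p-q\|_{\HS}^2\leq|p|/100$. There is a single infinitesimal $\alpha>0$ such that $\partial q(p)\leq\alpha|p|$ for all $p\in\mathcal P$ and $\Lambda|1-e|\leq\alpha m$. Set $\gamma:=\alpha^{1/4}$.

We run the following internal recursion. Put $S_0:=\Lambda(1-e)$. Given $S_{i-1}$, let $L_i:=1_{[0,\gamma]}(S_{i-1})$. If there is no nonzero projection $p\leq L_i$ with $\partial p\leq\epsilon_0|p|$, stop. Otherwise let $p_i$ be one of least rank. Since $S_{i-1}\geq S_0$, we have $p_i\in\mathcal P$. Put $q_i:=q(p_i)$ and $S_i:=S_{i-1}+q_i$.

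Writing $R=(1+S_{i-1})^{-1}$, we have
\begin{align*}
\Tr R-\Tr(1+S_i)^{-1}&=\Tr\big(Rq_i(1+q_iRq_i)^{-1}q_iR\big)\geq\tfrac12\|Rq_i\|_{\HS}^2\\
&\geq\tfrac12\Big(\frac1{1+\gamma}-\frac1{10}\Big)^2|p_i|\geq0.4\,|p_i|.
\end{align*}
So the recursion stops after some internal number $N$ of steps, and both $\sum_i|p_i|$ and $\sum_i|q_i|$ are at most $3m$.

Now put $R_{-1}:=1$, $R_i:=(1+\gamma^{-2}S_i)^{-1}$, and $\Delta_i:=R_{i-1}-R_i$. Each $\Delta_i$ is a positive contraction. Its rank is at most $|q_i|$ for $i\geq1$, and at most $|1-e|$ for $i=0$. Apply Lemma \ref{resolvent} with $a_0=\gamma^{-1}\Lambda^{1/2}(1-e)$, $a_j=\gamma^{-1}q_j$, and $a_j'=u_sa_ju_s^*$. As $\gamma^{-2}\alpha$ is infinitesimal, we obtain
\begin{equation}\label{energy}
\sum_i\partial\Delta_i=o(m),\qquad\partial R_N=o(m).
\end{equation}
We also have
\begin{equation}\label{leak}
\|(1-L_i)R_{i-1}(1-L_i)\|\leq\gamma\qquad(1\leq i\leq N+1).
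\end{equation}

Let $a>0$ be standard. By Lemma \ref{cut} and \eqref{energy}, there is $t\in[a,2a]$ such that $q=1_{(t,\infty)}(R_N)$ satisfies $\partial q=o(m)$. By \eqref{leak}, $q\leq L_{N+1}$. Since the recursion has stopped, $\epsilon_0|q|\leq\partial q$, and so $\Tr R_N\leq2am+o(m)$. As $a$ was arbitrary, $\Tr R_N=o(m)$, and therefore
\[
\sum_{i\geq1}\Tr\Delta_i=m-o(m).
\]
By \eqref{energy}, there is an infinitesimal $\eta>0$ with $\sum_i\partial\Delta_i\leq\eta^2m$. Since $\sum_i|q_i|\leq3m$, some $i\geq1$ satisfies
\[
\Tr\Delta_i\geq\tfrac14|q_i|+\eta^{-1}\partial\Delta_i.
\]
Fix this $i$. As $\Tr\Delta_i\leq|q_i|$, we have $\partial\Delta_i=o(|q_i|)$. Lemma \ref{cut} with $a=1/16$ gives a spectral projection $f$ of $\Delta_i$ such that
\[
|q_i|/8\leq|f|\leq|q_i|,\qquad\partial f=o(|f|),\qquad f\leq16\Delta_i\leq16R_{i-1}.
\]
By \eqref{leak}, $\|(1-L_i)f\|$ is infinitesimal, and hence so is $\|(1-e)f\|$. Consequently, the compressions $fu_sf$ define a signed representation in $\cM_{|f|}$.

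Suppose that it is not irreducible. Then its commutant contains a projection with trace in $(0,1/2]$. Lift it to $f'\leq f$, so that $0<|f'|\leq0.6|f|$ and $\partial f'=o(|f'|)$. Since $\|(1-L_i)f'\|$ is infinitesimal, the range projection $p$ of $L_if'$ has the same rank as $f'$ and is infinitesimally close to it in norm. Thus $p\leq L_i$ and $\partial p\leq\epsilon_0|p|$, while $0<|p|\leq0.6\cdot1.01|p_i|$. This contradicts the choice of $p_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
By Propositions \ref{piece} and \ref{irred}, $t:=\st(m/d^k)\geq1$. Suppose that $t$ is finite. If $p$ is a nonzero projection in the relative commutant of the representation, then we get a signed representation in the corner $p\cM_mp$, so $t\tau(p)\geq1$. The relative commutant is therefore finite-dimensional. Write $1$ as a sum of minimal projections $p_j$ of the relative commutant. By Proposition \ref{irred}, each $t\tau(p_j)$ is a positive integer, and so is their sum $t$.
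\end{proof}

\section{Failure of the permanence properties}\label{failure}

Let $M\subseteq\cM_d$ be the von Neumann algebra generated by $\sigma(G)$.

\begin{thm}\label{main}
$M$ is a separable II$_1$ factor with property (T). For integers $k,l\geq1$ and reals $s,t>0$, the following hold.
\begin{enumerate}
\item $(M^{\otimes k})^s$ is $(M^{\otimes l})^t$-embeddable if and only if either $k<l$, or $k=l$ and $t/s$ is an integer.
\item $M^{\otimes(k+1)}$ is not $(M^{\otimes k}\ot\R)$-embeddable.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{dimension}, $G$ has no signed representation in a proper corner of $\cM_d$. So $\sigma$ is irreducible, and $M$ is a factor. As $d$ is nonstandard, the same theorem shows that $G$ has no signed representation in a matrix algebra of standard size. So $M$ is of type II$_1$. It is separable and has property (T), being generated by the image of a countable Kazhdan group.

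(1) Amplification commutes with ultrapowers, so we may assume that $s=1$. In the cases listed, $(M^{\otimes l})^t$ itself contains $M^{\otimes k}$ as a tensor factor. Conversely, choose $m$ with $\st(m/d^l)=t$. By Fact \ref{hull}, $(M^{\otimes l})^t$ embeds into $\cM_m$. If $M^{\otimes k}$ is $(M^{\otimes l})^t$-embeddable, then it also embeds into $\cM_m$, and $\sigma^{\otimes k}$ gives a signed representation of $G^k$ there. Now $\st(m/d^k)$ is $0$ if $k>l$, and it is $t$ if $k=l$. Theorem \ref{dimension} gives the result.

(2) Since $\R$ embeds into $\cM_{2^\nu}$, the factor $M^{\otimes k}\ot\R$ embeds into $\cM_m$ for $m=2^\nu d^k$. As $\st(m/d^{k+1})=0$, there is no signed representation of $G^{k+1}$ in $\cM_m$.
\end{proof}

In particular, none of $M_2(M)$, $M\ot\R$, and $M\ot M$ is $M$-embeddable. The factors $M^t$ with $1\leq t<2$ have continuum many pairwise incomparable universal theories, and the McDuff factors $M^{\otimes k}\ot\R$ have strictly increasing ones.

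\begin{cor}\label{sums}
Let $M^\cU$ be an ultrapower of $M$ with respect to a free ultrafilter.
\begin{enumerate}
\item Every embedding of $M$ into $M^\cU$ has trivial relative commutant.
\item For some $j$, the set of joint $*$-distributions of $j$-tuples of unitaries in $M^\cU$ is not convex.
\item No II$_1$ factor with the same universal theory as $M$ has property Gamma.
\end{enumerate}
\end{cor}

\begin{proof}
(1) A nontrivial projection in the relative commutant would make $M$ be $M^t$-embeddable for some $t<1$.

(2) Let $S$ be a finite generating set of $G$. Consider the average of the distribution of $(\sigma(s))_{s\in S}$ and that of $(1,\dots,1)$. A tuple in $M^\cU$ with this distribution defines a representation of $G$ in which $z$ has trace $0$. Cutting down to the projection where $z=-1$ gives a signed representation in $(M^{1/2})^\cU$, and hence one in $\cM_{d/2}$. This contradicts Theorem \ref{dimension}.

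(3) Such a factor $N$ has an ultrapower that contains $M$. If $N$ had property Gamma, then by saturation this copy of $M$ would commute with a projection $p$ of trace $1/2$. The algebra generated by $M$ and $p$ is $M$-embeddable, which contradicts (1).
\end{proof}

We now use our freedom in the choice of $\mathsf S$.

\begin{thm}\label{effective}
Let $T$ be an effectively enumerable set of sentences in the language of tracial von Neumann algebras, all true in $\R$. Then there is a factor $M$ as in Theorem \ref{main} that embeds into a model of $T$.
\end{thm}

\begin{proof}
We may assume that $T$ contains the axioms for tracial von Neumann algebras. By running proofs from $T$, enumerate the provable conditions $\psi\leq q$, where $\psi$ is a restricted universal sentence and $q$ is rational. Each of them holds in $\R$, and hence in every $M_m(\C)$. For each such condition, add to $\mathsf S$ the true sentence asserting that it holds in all matrix algebras. The enlarged set is still effectively enumerable, so the whole construction applies to it.

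The value of $\psi$ in $\cM_d$ is the standard part of its internal value. So $\cM_d$, and with it $M$, satisfies all of these conditions. By the completeness and compactness theorems, $M$ embeds into a model of $T$.
\end{proof}

No such $M$ has QWEP, for otherwise $M_2(M)$ would be $\R$-embeddable and hence $M$-embeddable. So Theorem \ref{effective} recovers the theorem of \cite{GH} that no effectively enumerable subset of the theory of $\R$ has only QWEP models. It also sharpens the tracial non-closure result of \cite{AGH}:

\begin{cor}
There is a sequence of II$_1$ factors, each satisfying the conclusions of Theorem \ref{main}, whose ultraproduct has QWEP.
\end{cor}

\begin{proof}
Apply Theorem \ref{effective} to the finite initial segments of a countable axiomatization of the universal theory of $\R$.
\end{proof}

\section{Failure of tensor permanence in type III$_1$}

Recall that a \textbf{W*-probability space} is a von Neumann algebra with a distinguished faithful normal state. Embeddings are required to preserve the state and to admit a state-preserving conditional expectation, and ultrapowers are Ocneanu ultrapowers. Realize $\R_\infty$ as an infinite tensor product of matrix algebras, with product state $\psi$. Equip the III$_1$ factor $M^{\otimes k}\ot\R_\infty$ with the state $\varphi=\tau\otimes\psi$.

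\begin{thm}\label{typeIII}
The W*-probability space $(M^{\otimes(k+1)},\tau)$ does not embed into an ultrapower of $(M^{\otimes k}\ot\R_\infty,\varphi)$. In particular, the III$_1$ factors $M^{\otimes k}\ot\R_\infty$ have pairwise distinct universal theories, and the tensor square of $M\ot\R_\infty$ does not embed into an ultrapower of $M\ot\R_\infty$.
\end{thm}

\begin{proof}
Suppose that there is such an embedding. Its image lies in the centralizer of the ultrapower state, so this centralizer contains a signed representation of $G^{k+1}$. Let $S$, $\cN$, and $\chi$ be as in Section \ref{pieces}, for this group. Fix $\epsilon>0$ and a finite set $\cN_0\subseteq\cN$.

A bounded sequence representing an element of the centralizer asymptotically commutes with $\varphi$ in the norm of the predual \cite[Lemma 4.36]{AH}. So there are unitaries $u_s\in M^{\otimes k}\ot\R_\infty$ with
\[
\|[u_s,\varphi]\|<\epsilon\quad(s\in S),\qquad\varphi(|u_w-\chi(w)|^2)<\epsilon\quad(w\in\cN_0).
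\]
By the Kaplansky density theorem, we may take them in $M^{\otimes k}\otimes M_l(\C)$, where $M_l(\C)$ is a finite stage of the infinite tensor product.

Let $h\in1\otimes M_l(\C)$ be the density of $\varphi$ on this algebra, with respect to its trace $\tau$, and put $p_t=1_{(t,\infty)}(h)$. Then $\int_0^\infty p_t\,dt=h$, so
\[
\int_0^\infty\tau(p_t)\,dt=1,\qquad\int_0^\infty\|(u_w-\chi(w))p_t\|_2^2\,dt<\epsilon.
\]
Connes' inequality \cite[Section 1.2]{Co} and the Powers--St\o rmer inequality give
\[
\int_0^\infty\|[u_s,p_t]\|_2^2\,dt\leq2\|[u_s,h^{1/2}]\|_2\leq2\|[u_s,h]\|_1^{1/2}<2\sqrt\epsilon.
\]
Hence there is $t$ with $p_t\neq0$ for which the sum of these integrands, over $s\in S$ and $w\in\cN_0$, is at most $(2|S|\sqrt\epsilon+|\cN_0|\epsilon)\tau(p_t)$.

The compressions $p_tu_sp_t$ lie in $M^{\otimes k}\otimes p_tM_l(\C)p_t$, which embeds into $M^{\otimes k}\ot\R$. Since $\epsilon$ and $\cN_0$ were arbitrary, the equations for a signed representation of $G^{k+1}$ have approximate solutions in $M^{\otimes k}\ot\R$. By Fact \ref{hull}, they have an exact solution in $\cM_m$ for $m=2^\nu d^k$. This contradicts Theorem \ref{dimension}.
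\end{proof}

\begin{thebibliography}{99}

\bibitem{ALT} V. Alekseev, J. Liu, and A. Thom, \emph{Spectral gap, internality of relative commutants, and non-hyperlinear groups}, arXiv:2609.37761.

\bibitem{AT} V. Alekseev and A. Thom, \emph{Centralizers of sofic approximations of Kazhdan groups}, arXiv:2608.05362.

\bibitem{AH} H. Ando and U. Haagerup, \emph{Ultraproducts of von Neumann algebras}, J. Funct. Anal. \textbf{266} (2014).

\bibitem{AGH} J. Arulseelan, I. Goldbring, and B. Hart, \emph{The undecidability of having the QWEP}, arXiv preprint, 2022.

\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H\aa stad, M. Kiwi, and M. Sudan, \emph{Linearity testing in characteristic two}, IEEE Trans. Inform. Theory \textbf{42} (1996).

\bibitem{BLR} M. Blum, M. Luby, and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993).

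\bibitem{BW} M. Bridson and H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. \textbf{202} (2015).

\bibitem{BJ} P. Burton and K. Juschenko, \emph{The dyadic de Cornulier--Thom group is hyperlinear and nonsofic}, arXiv:2612.02968.

\bibitem{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976).

\bibitem{dC} Y. de Cornulier, \emph{Finitely presentable, non-Hopfian groups with Kazhdan's Property (T) and infinite outer automorphism group}, Proc. Amer. Math. Soc. \textbf{135} (2007).

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010).

\bibitem{FHS} I. Farah, B. Hart, and D. Sherman, \emph{Model theory of operator algebras III: elementary equivalence and II$_1$ factors}, Bull. Lond. Math. Soc. \textbf{46} (2014).

\bibitem{FJP} I. Farah, D. Jekel, and J. Pi, \emph{Quantum expanders and quantifier reduction for tracial von Neumann algebras}, arXiv:2310.06197.

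\bibitem{GH} I. Goldbring and B. Hart, \emph{The universal theory of the hyperfinite II$_1$ factor is not computable}, Bull. Symb. Log. \textbf{30} (2024).

\bibitem{GoHa} W. T. Gowers and O. Hatami, \emph{Inverse and stability theorems for approximate representations of finite groups}, Sb. Math. \textbf{208} (2017).

\bibitem{mip} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{$\operatorname{MIP}^*=\operatorname{RE}$}, arXiv:2001.04383.

\bibitem{Ka} M. Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. \textbf{170} (2007).

\bibitem{Kun} G. Kun, \emph{On sofic approximations of property (T) groups}, arXiv:1606.04471.

\bibitem{KT} G. Kun and A. Thom, \emph{Inapproximability of actions and Kazhdan's property (T)}, arXiv:1901.03963.

\bibitem{Oz} N. Ozawa, \emph{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu \textbf{15} (2016).

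\bibitem{Pe} J. Peterson, \emph{On ultraproduct approximations and property (T) factors}, arXiv:2605.16669.

\bibitem{PV} S. Popa and S. Vaes, \emph{W*-rigidity paradigms for embeddings of II$_1$ factors}, Comm. Math. Phys. \textbf{395} (2022).

\bibitem{Sl} A. M. Slobodskoi, \emph{Undecidability of the universal theory of finite groups}, Algebra i Logika \textbf{20} (1981).

\bibitem{Th} A. Thom, \emph{Examples of hyperlinear groups without factorization property}, Groups Geom. Dyn. \textbf{4} (2010).

\bibitem{new1} \emph{$\operatorname{MIP}^*=\operatorname{RE}$ and $\operatorname{MIP}^*_0=\Pi^0_2$ without recursive compression}, arXiv:2612.47651.

\bibitem{new2} \emph{LIN-$\operatorname{MIP}^*=\operatorname{RE}$ with perfect completeness and optimal communication}, arXiv:2612.47756.

\end{thebibliography}

\end{document}
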